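\documentclass[12pt]{article}

\usepackage{amsmath,amssymb}
\usepackage{fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\sd}{\mathbin{\triangle}}

\begin{document}

\title{An exact criterion for ergodicity on flat surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a necessary and sufficient condition, in terms of the flat geometry along a Teichm\"uller ray, for its vertical foliation to be ergodic. Ergodicity fails exactly when the surface can be cut into two large parts at every time, so that the squared lengths of the cuts and the areas which change sides are both summable. The same condition counts the ergodic components. It comes with a spectral gap estimate for the Hodge norm along geodesic segments of any length, in any stratum. In genus 2, ergodicity is equivalent to the divergence of a single integral. In each genus $g\geq 3$ we construct two rays which are exponentially asymptotic in moduli space, one uniquely ergodic and the other with $g-1$ ergodic measures.
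\end{abstract}

\tableofcontents

\section{Introduction}

Let $(X,q)$ be a half-translation surface of area one, and let $(X_t,q_t)$, $t\geq0$, be its Teichm\"uller ray. Masur \cite{Masur} proved that a minimal vertical foliation is uniquely ergodic if the ray has an accumulation point in moduli space. The converse is false \cite{CM}. Cheung and Eskin \cite{CE} allowed the ray to diverge slowly, and Trevi\~no and Smith obtained an integral test in terms of the flat systole.

\begin{theorem}[\cite{Trevino}, \cite{Smith}]
If $\int_0^\infty \mathrm{sys}(X_t,q_t)^2\,dt=\infty$, then the vertical foliation is uniquely ergodic.
\end{theorem}

Behind this test is a lower bound for the spectral gap of the Hodge norm. Frankel \cite{Frankel} improved that bound by replacing the systole with the \emph{hourglass ratio}, which is small only if short curves cut the surface into two comparatively large parts. He asked whether his bound is sharp, and whether such quantities control the number of ergodic measures. Qualitative relations between ergodic measures and the degeneration of $X_t$ appear in \cite{McMullen}, \cite{LM} and \cite{CMW}.

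These tests work in one direction. In the other direction there is the construction of Masur and Smillie \cite{MS}, which goes back to Veech \cite{Veech} and produces an invariant set as a limit of subsurfaces. As far as we know, the two directions have been made to meet only in special families. The closest result is in \cite{CE}, which sketches a characterization of the nonergodic directions on a double cover of a torus branched over two points.

We make them meet for all flat surfaces. Instead of choosing the best cut separately at each time, we follow one cut along the ray and charge for the area that crosses it.

Identify all the $X_t$ with $X$ by the Teichm\"uller maps, and write $|Y|$ for the area of $Y\subset X$. A \emph{piece} is a subsurface bounded by saddle connections with disjoint interiors. It may be disconnected, empty, or all of $X$. Let $\ell_t(Y)$ be the length of its boundary in the $q_t$-metric.

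\begin{definition}
An \emph{hourglass} of duration $T\in\{0,1,\dots,\infty\}$ is a sequence $\mathbf Y$ of pieces $Y_j$, indexed by the integers $0\leq j\leq T$. Its \emph{cost} is
$$\cost(\mathbf Y)=\sum_{j\leq T}\ell_j(Y_j)^2+\sum_{j<T}|Y_j\sd Y_{j+1}|.$$
It is a \emph{Delaunay hourglass} if each $Y_j$ is a union of Delaunay triangles of $(X_j,q_j)$.
\end{definition}

If the duration is infinite and the cost is finite, the $Y_j$ converge in measure to a set, which we call the \emph{limit} of the hourglass. A set is \emph{invariant} if it agrees almost everywhere with a union of vertical leaves, and $(X,q)$ is \emph{ergodic} if every invariant set has area $0$ or $1$. Constants $C$ depend only on the genus $g$ and the number $n$ of marked points.

\begin{theorem}\label{Main}
Let $(X,q)$ belong to any stratum and have no cylinder of closed vertical leaves.
\begin{itemize}
\item[(a)] $(X,q)$ is ergodic if and only if
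$$\sum_{j=0}^\infty\Big(\ell_j(Y_j)^2+|Y_j\sd Y_{j+1}|\Big)=\infty$$
for every sequence of pieces with $0<\liminf|Y_j|\leq\limsup|Y_j|<1$.
\item[(b)] A set $A$ is invariant if and only if it is the limit of an hourglass of finite cost. One can then choose a Delaunay hourglass of cost at most $C|A|$.
\item[(c)] The number of ergodic components of the area measure is the largest $k$ for which there are $k$ infinite hourglasses of finite cost, with disjoint interiors at each time and with limits of positive area.
\end{itemize}
\end{theorem}

That a finite cost produces an invariant set is the argument of Masur and Smillie. The new statement is the converse: every invariant set arises from their construction, with a cut at \emph{every} time and with square-summable lengths. Moreover, only a bounded number of pieces need to be considered at each time.

\begin{corollary}\label{UE}
A minimal vertical foliation is uniquely ergodic if and only if the condition in Theorem~\ref{Main}(a) holds on every Teichm\"uller ray directed by one of its transverse measures. Its number of ergodic measures is the maximum, over these rays, of the number $k$ in Theorem~\ref{Main}(c).
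\end{corollary}

Remark: On a single ray, our criterion decides ergodicity of the measure directing that ray. We do not obtain an exact test for unique ergodicity from one ray alone. The two properties agree for branched covers of uniquely ergodic flows, but not in general.

The proof also works in finite time. Define the \emph{hourglass ratio of a segment} by
$$H(X,q;T)^2=\min\left\{1,\ \min_{\mathbf Y}\frac{\cost(\mathbf Y)}{\min(|Y_0|,1-|Y_0|)}\right\},$$
where $\mathbf Y$ runs over the Delaunay hourglasses of duration $T$ with $0<|Y_0|<1$. For $T=0$ this is a version of Frankel's ratio. Let $V_0$ be the symplectic complement of the tautological plane in the odd cohomology of the orienting double cover, and let $\|\cdot\|_t$ be the Hodge norm at time $t$.

\begin{theorem}\label{Gap}
For every $(X,q)$, every integer $T\geq1$ and every nonzero $c\in V_0$,
$$\left|\log\frac{\|c\|_T}{\|c\|_0}\right|\leq T-\frac{H(X,q;T)^2}{C}.$$
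\end{theorem}

The constant does not depend on $T$. We will see that this estimate, applied to consecutive segments, gives an unbounded total gain over the trivial bound on every ergodic ray.

It remains to ask whether the second term in the cost is needed. Let $\mathrm{gap}(X,q)$ be $1$ minus the largest logarithmic derivative of the Hodge norm on $V_0$ at $(X,q)$. In genus 2 it is enough to look at one surface at a time.

\begin{theorem}\label{GenusTwo}
A translation surface of genus 2 with no vertical cylinder is ergodic if and only if $\int_0^\infty\mathrm{gap}(X_t,q_t)\,dt=\infty$. The same holds for any half-translation surface with no vertical cylinder and $\dim V_0=2$.
\end{theorem}

In higher genus the shapes of the surfaces $X_t$ do not suffice, even if they are known with exponentially small error.

\begin{theorem}\label{Twins}
For each $g\geq3$ there are translation surfaces $X,X'$ of genus $g$, with simple zeros and minimal vertical foliations, such that:
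\begin{itemize}
\item $X$ is uniquely ergodic, and $X'$ has exactly $g-1$ ergodic measures;
\item for all large $t$ there is a homeomorphism $X'_t\to X_t$ which is $(1+O(e^{-t/3}))$-bi-Lipschitz for the flat metrics.
\end{itemize}
In particular the two rays are exponentially asymptotic in moduli space.
\end{theorem}

Thus, when $g\geq3$, no test that depends only on the individual surfaces $X_t$ up to bounded distortion can characterize ergodicity or unique ergodicity.

The proof of Theorem~\ref{Main} has three parts. First, the harmonic representatives of a cohomology class give meromorphic functions on the $X_t$ whose increments are controlled like those of a martingale. This is an integrated form of Forni's variational formula \cite{Forni}; its infinitesimal form is the basis of \cite{Trevino} and \cite{Frankel}. Second, each of these functions is nearly constant on Delaunay triangles. Third, we choose level sets of the resulting step functions so that little area changes sides. The model for the last part is Sonin's decomposition-separation theorem for finite Markov chains \cite{Sonin}. We prove a quantitative version that needs neither a Markov chain nor a martingale.

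\section{Flat Surfaces and Harmonic Representatives}

\subsection{Teichm\"uller Rays}

Assume $3g-3+n>0$. The surface $X$ is compact, and $q$ has at most simple poles, all at marked points. Let $\Sigma$ be the set of zeros and marked points. It is nonempty and has at most $4g-4+2n$ elements. In a chart where $q=(dx+i\,dy)^2$, we have $q_t=\omega_t^2$ with
$$\omega_t=e^t\,dx+ie^{-t}\,dy.$$
Area, saddle connections and vertical leaves do not depend on $t$. For a function $f$ on $X$ we write $\|f\|$ for its $L^2$ norm. It is \emph{invariant} if $\partial_yf=0$ in the sense of distributions in each chart. A set is invariant exactly when its characteristic function is.

If there is no vertical cylinder, then $X$ is a finite union of minimal components bounded by vertical saddle connections, and each of them has a dense leaf. See \cite{MT}.

\subsection{The Hodge Norm Along a Segment}

If $q$ is not a square, let $\tilde X$ be the orienting double cover and let $V=H^1_{odd}(\tilde X;\rr)$. If $q$ is a square, let $\tilde X=X$ and $V=H^1(X;\rr)$. The forms $dx,dy,\omega_t$ are defined on $\tilde X$. We normalize integrals over $\tilde X$ so that its area is one.

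The space $V_0\subset V$ is the complement of $[dx]$ and $[dy]$ for the intersection form $c\cdot c'$. It is preserved by the Hodge star operator of each $\tilde X_t$. Hence the Hodge norm on $V_0$ is its own dual with respect to the intersection form.

The identity maps between the surfaces $\tilde X_t$ are quasiconformal. So the spaces of closed $L^2$ forms and of exact forms $dv$, $v\in W^{1,2}$, do not depend on $t$. On $1$-forms we use the inner product
$$\langle P\,dx+Q\,dy,\ P'\,dx+Q'\,dy\rangle_t=\int PP'+e^{4t}QQ',$$
which is $e^{2t}$ times the usual $L^2$ product on $\tilde X_t$. Harmonic forms on $\tilde X_t$ are orthogonal to exact forms for this product.

Fix $c\in V$. Write the holomorphic form on $\tilde X_t$ whose real part represents $e^tc$ as $m_t\omega_t$, and put $m_t=a_t+ib_t$. The function $m_t$ descends to $X_t$, where it is square integrable and holomorphic off $\Sigma$. The harmonic representative of $c$ is
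$$\alpha_t=a_t\,dx-e^{-2t}b_t\,dy,$$
and we set
$$E(t)=\langle\alpha_t,\alpha_t\rangle_t=\|a_t\|^2+\|b_t\|^2=e^{2t}\|c\|_t^2.$$
The class $c$ lies in $V_0$ exactly when $m_t$ has mean zero.

\begin{lemma}\label{Energy}
Let $s<t$ and $\kappa=e^{-2(t-s)}$. Then
\begin{align}
E(t)-E(s)&=\|a_t-a_s\|^2+\|\kappa b_t-b_s\|^2+(1-\kappa^2)\|b_t\|^2,\label{E1}\\
E(t)&\leq\|a_s\|^2+\kappa^{-2}\|b_s\|^2,\label{E2}\\
E(t)^2&\leq E(s)\left(\|a_t\|^2+\kappa^{-2}\|b_t\|^2\right).\label{E3}
\end{align}
\end{lemma}

Proof: The form $\alpha_t-\alpha_s$ is exact, so it is orthogonal to $\alpha_s$ at time $s$. By the Pythagorean theorem,
$$\|a_t\|^2+\kappa^2\|b_t\|^2=\langle\alpha_t,\alpha_t\rangle_s=E(s)+\|a_t-a_s\|^2+\|\kappa b_t-b_s\|^2.$$
This is (\ref{E1}). The same form is orthogonal to $\alpha_t$ at time $t$. Therefore $E(t)\leq\langle\alpha_s,\alpha_s\rangle_t$, which is (\ref{E2}). Also $E(t)=\langle\alpha_s,\alpha_t\rangle_t=\int a_sa_t+\kappa^{-1}b_sb_t$, and the Cauchy-Schwarz inequality gives (\ref{E3}). $\Box$

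In particular $E$ is nondecreasing. For integers $j<k$ we have $\kappa\leq e^{-2}$, so (\ref{E1}) gives
\begin{equation}\label{Increments}
\|a_k-a_j\|^2+\|b_j\|^2+\|b_k\|^2\leq C\,(E(k)-E(j)).
\end{equation}
It will be essential that the constant does not grow with $k-j$. Summing over consecutive integers, we also get
\begin{equation}\label{Summable}
\sum_{j=0}^T\|b_j\|^2\leq C\,(E(T)-E(0))\qquad(T\geq1).
\end{equation}

\subsection{Invariant Functions}

\begin{lemma}\label{Invariant}
(a) If $E$ is bounded, then $a_t$ converges in $L^2$ to an invariant function $a_\infty$, and $a_\infty\,dx$ represents $c$.

(b) Suppose there is no vertical cylinder, and let $f$ be a bounded invariant function on $X$. Then $f\,dx$ is closed, and for $c=[f\,dx]$ we have $E(t)\leq\|f\|^2$ and $a_\infty=f$.
\end{lemma}

Proof: (a) By (\ref{E1}), $a_t$ is Cauchy as $t\to\infty$. Also $e^{-2t}b_t\to0$. So $\alpha_t\to a_\infty\,dx$ in $L^2$. The limit is closed and represents $c$, and being closed means that $\partial_ya_\infty=0$.

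(b) The form $f\,dx$ is bounded and is closed away from finitely many points, so it is closed. Since $\alpha_t$ has the least norm in its class, $E(t)\leq\langle f\,dx,f\,dx\rangle_t=\|f\|^2$. By (a), $(f-a_\infty)\,dx=dv$ for some $v\in W^{1,2}(\tilde X)$. On any rectangle, $v$ is a $W^{1,2}$ function of $x$ alone. It is therefore continuous away from the singularities and constant along vertical leaves. Hence it is constant on the interior of each minimal component, and $dv=0$. $\Box$

Under the hypothesis of (b), the map $f\mapsto[f\,dx]$ is thus injective. So there are only finitely many ergodic components.

\section{Estimates for Meromorphic Functions}

\subsection{Notation}

In this section $(X,q)$ is a single surface, and $m=a+ib$ is a square integrable function which is holomorphic on $X\setminus\Sigma$. Let $\delta(p)$ be the distance from $p$ to $\Sigma$. Every point is joined to a nearest point of $\Sigma$ by a straight segment, and the sum of the cone angles is bounded. Therefore
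\begin{equation}\label{AreaBound}
|\{\delta\leq\rho\}|\leq C\rho^2\qquad\text{for all }\rho>0.
\end{equation}

\subsection{The Gradient Away From the Singularities}

The next estimate is standard when the ball in it is an embedded disk, and it is used in that form in \cite{Trevino} and \cite{Frankel}. We need to know that it remains true in thin cylinders.

\begin{lemma}\label{Gradient}
Let $p\notin\Sigma$, and let $\beta$ be the $L^2$ norm of $b$ on the ball of radius $\delta(p)/2$ about $p$. Then $|m'(p)|\leq C\beta/\delta(p)^2$, where the derivative is taken in a flat chart.
\end{lemma}

Proof: Lifting to $\tilde X$, we may assume that $X$ is a translation surface. We have $|m'|=|\nabla b|$, and $b$ is harmonic. So at the center of an embedded Euclidean disk $D$ of radius $\rho$,
\begin{equation}\label{Disk}
|m'|\leq C\rho^{-2}\|b\|_{L^2(D)}.
\end{equation}
Put $\delta=\delta(p)$, and let $\phi:\{|z|<\delta\}\to X\setminus\Sigma$ be the local translation with $\phi(0)=p$. Call $w\neq0$ a period if $\phi(z+w)=\phi(z)$ for some $z$. This identity then holds wherever both sides are defined, because that domain is connected. If no period is shorter than $\delta/10$, apply (\ref{Disk}) with $\rho=\delta/20$.

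Otherwise let $w$ be a shortest period, and rotate so that $w>0$. Gluing two sides of the rectangle $|\mathrm{Re}\,z|\leq w/2$, $|\mathrm{Im}\,z|<\delta/4$ gives a cylinder, which $\phi$ maps into the ball of radius $\delta/2$ about $p$.

This map is injective. Indeed, two points with the same image would give a period $w'$ which is either real and shorter than $w$, or non-real and shorter than $3\delta/5$. The first case contradicts the choice of $w$. In the second case, the parallelogram spanned by $w$ and $w'$ gives a local isometry from a torus into $X\setminus\Sigma$. Its image would be open and closed in $X$, which is impossible since $\Sigma\neq\emptyset$.

By (\ref{Disk}) with $\rho=w/2$, we have $|m'|\leq C\beta w^{-2}$ where $|\mathrm{Im}\,z|\leq\delta/8$. Since $m$ is periodic, the expansion $m'=\sum c_ke^{2\pi ikz/w}$ has no constant term. Computing $c_k$ on the circles $\mathrm{Im}\,z=\pm\delta/8$ gives $|c_k|\leq C\beta w^{-2}e^{-\pi|k|\delta/(4w)}$. Hence
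$$|m'(p)|\leq C\beta w^{-2}e^{-\pi\delta/(4w)}\leq C\beta\delta^{-2}.\quad\Box$$

\subsection{Meromorphic Functions on Delaunay Triangles}

Every $(X,q)$ has a \emph{Delaunay triangulation} with vertex set $\Sigma$; see \cite[Section 4]{MS}. Its edges are saddle connections. Each of its triangles is inscribed in a Euclidean disk whose interior maps to $X\setminus\Sigma$ by a local isometry. We fix one such triangulation for each surface. It has at most $N=12g-12+4n$ triangles.

\begin{proposition}\label{Step}
Let $u$ be the function whose value on each Delaunay triangle is the value of $a$ at the center of the circumscribed disk. Then
\begin{itemize}
\item[(a)] $\|a-u\|\leq C\|b\|$;
\item[(b)] the jump of $u$ across an edge of length $l$ is at most $C\|b\|/l$.
\end{itemize}
\end{proposition}

Proof: (a) We sum over dyadic shells, as Frankel does on expanding annuli. For $i\in\zz$ let $S_i=\{2^i\leq\delta<2^{i+1}\}$, and let $\beta_i$ be the $L^2$ norm of $b$ on $S_{i-1}\cup S_i\cup S_{i+1}$. Then $\sum\beta_i^2=3\|b\|^2$. By Lemma~\ref{Gradient}, $|m'|\leq C4^{-i}\beta_i$ on $S_i$.

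Let $p\in S_i$ be an interior point of a triangle, and move from $p$ straight to the center of the circumscribed disk. After a distance $s$ we are at least $s$ from the boundary of that disk, so $\delta\geq s$. We also have $\delta\geq\delta(p)-s$, and therefore $\delta\geq(\delta(p)+s)/3$. Thus the path meets $S_k$ only for $k\geq i-2$, and spends length at most $6\cdot2^k$ there. It follows that
$$|a(p)-u(p)|\leq C\sum_{k\geq i-2}2^{-k}\beta_k.$$
By (\ref{AreaBound}) and Young's inequality for convolutions on $\zz$,
$$\|a-u\|^2\leq C\sum_i\Big(\sum_{k\geq i-2}2^{i-k}\beta_k\Big)^2\leq C\sum_k\beta_k^2\leq C\|b\|^2.$$

(b) Develop the two triangles adjacent to the edge into the plane, together with their disks. The two local isometries agree on the intersection of the disks, so the union maps to $X\setminus\Sigma$. The segment joining the centers lies on the perpendicular bisector of the edge. Consider a point of this segment at signed distance $s$ from the midpoint of the edge. The open disk about it whose boundary passes through the endpoints of the edge lies in the union of the two disks. So $\delta^2\geq l^2/4+s^2$ at that point. By Lemma~\ref{Gradient}, the jump is at most
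$$C\|b\|\int_{-\infty}^\infty\frac{ds}{l^2/4+s^2}\leq\frac{C\|b\|}{l}.\quad\Box$$

\section{The Case of Genus 2}

Before the general argument we treat the case $\dim V_0=2$. Here there is only one direction in which the Hodge norm can contract at nearly the maximal rate, and no cuts have to be chosen.

For nonzero $c\in V_0$ put $\sigma_t=\|b_t\|/\sqrt{E(t)}$, and let $\epsilon_t$ be the minimum of $\sigma_t^2$ over all such $c$. Forni's formula \cite[Lemma $2.1'$]{Forni} reads $\frac{d}{dt}\log\|c\|_t=-1+2\sigma_t^2$. Multiplying $m_t$ by $i$ replaces $\sigma_t^2$ by $1-\sigma_t^2$. So $\mathrm{gap}(X_t,q_t)=2\epsilon_t$.

Proof of Theorem~\ref{GenusTwo}:

STEP 1: The integral converges if and only if $\sum_j\epsilon_j$ does.

Comparing (\ref{E1}) with (\ref{E2}) gives $\|b_t\|\leq\kappa^{-1}\|b_s\|$. Since $E$ is nondecreasing,
\begin{equation}\label{Sigma}
\sigma_t\leq e^{2(t-s)}\sigma_s\qquad(s<t).
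\end{equation}
Hence $e^{-4}\epsilon_{j+1}\leq\epsilon_t\leq e^4\epsilon_j$ for $j\leq t\leq j+1$.

STEP 2: If $(X,q)$ is not ergodic, then $\sum\epsilon_j<\infty$.

Take a nonzero bounded invariant function $f$ of mean zero. By Lemma~\ref{Invariant}, $c=[f\,dx]$ is a nonzero class in $V_0$ for which $E$ is bounded. Since $\epsilon_j\leq\|b_j\|^2/E(0)$, the claim follows from (\ref{Summable}).

From now on assume that $\sum\epsilon_j<\infty$. Fix $J$ such that $\epsilon_j\leq10^{-5}$ for $j\geq J$. Let $L_j\subset V_0$ be the line on which $\sigma_j^2=\epsilon_j$. Let $\psi_j$ be the sine of the angle between $c$ and $L_j$, measured with the Hodge norm at time $j$. Then $\sigma_j^2=\epsilon_j(1-\psi_j^2)+(1-\epsilon_j)\psi_j^2$, so
\begin{equation}\label{Angle}
\psi_j^2/2\leq\sigma_j^2\leq\epsilon_j+\psi_j^2.
\end{equation}

STEP 3: If $j\geq J$ and $\psi_{j+1}\leq1/10$, then $\psi_j\leq\frac12\psi_{j+1}+6\sqrt{\epsilon_j}\leq1/10$.

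Let $c'$ span $L_j$. By (\ref{Sigma}) and (\ref{Angle}), the sine of the angle between $c'$ and $L_{j+1}$ at time $j+1$ is at most $11\sqrt{\epsilon_j}$. The parallelogram spanned by $c$ and $c'$ has area $|c\cdot c'|$ at all times. Therefore
$$\psi_j\leq\frac{\|c\|_{j+1}}{\|c\|_j}\cdot\frac{\|c'\|_{j+1}}{\|c'\|_j}\left(\psi_{j+1}+11\sqrt{\epsilon_j}\right).$$
By (\ref{E3}) the first ratio is at most $e^{-1}(1+e^4\sigma_{j+1}^2)^{1/2}$. By (\ref{E2}) the second is at most $e^{-1}(1+e^4\epsilon_j)^{1/2}$. Since $\sigma_{j+1}^2\leq0.011$, their product is less than $1/2$.

STEP 4: $(X,q)$ is not ergodic.

For $T>J$ take $c\in L_T$ with $E(J)=1$. Then $\psi_T=0$, and Step 3 applies for $j=T-1,\dots,J$ in turn. The triangle inequality in $\ell^2$ gives $\sum_{j=J}^T\psi_j^2\leq144\sum\epsilon_j$. By (\ref{E2}) and (\ref{Angle}),
$$E(T)\leq\prod_{j=J}^{T-1}(1+e^4\sigma_j^2)\leq\exp\Big(145e^4\sum\epsilon_j\Big).$$
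The same bound holds for $E(t)$ when $t\leq T$. A subsequential limit of these classes as $T\to\infty$ is therefore a nonzero class in $V_0$ for which $E$ is bounded. Lemma~\ref{Invariant}(a) gives a nonzero invariant function of mean zero. $\Box$

Remark: Keane's examples \cite{Keane} give minimal foliations in genus 2 with two ergodic measures. Along a ray directed by one of the two, the integral in Theorem~\ref{GenusTwo} diverges. So divergence of the integral of the spectral gap does not imply unique ergodicity.

\section{Separating the Values of Step Functions}

We want to turn the step functions of Proposition~\ref{Step} into pieces by taking level sets. A fixed level is not good enough, because a large triangle may cross it many times by very small amounts. We therefore let the level move.

\begin{lemma}\label{Separation}
For each integer $N\geq0$ there is a constant $K_N$ with the following property. Let $u_j$ be measurable functions on $X$, each taking finitely many real values, indexed by an interval of integers which is bounded below. Let $F_j$ be a bounded nondecreasing sequence with
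$$\|u_k-u_j\|^2\leq F_k-F_j\qquad\text{for all }j<k.$$
Let $I$ be an open interval of length $h$ containing at most $N$ values of each $u_j$. Then there are $\theta_j\in I$ such that
\begin{itemize}
\item[(a)] every value of $u_j$ is at distance at least $9^{-N}h/2$ from $\theta_j$;
\item[(b)] the sets $Y_j=\{u_j>\theta_j\}$ satisfy $\sum_j|Y_j\sd Y_{j+1}|\leq K_Nh^{-2}(\sup F-\inf F)$.
\end{itemize}
\end{lemma}

Proof: We use induction on $N$. If $N=0$, let every $\theta_j$ be the midpoint of $I$. On $Y_j\sd Y_{j+1}$ we have $|u_{j+1}-u_j|\geq h$, so Chebyshev's inequality gives (b) with $K_0=1$.

Let $N\geq1$. After an affine change of the values, and the corresponding rescaling of $F$, we may assume $I=(0,9)$.

STEP 1: We divide the indices into consecutive blocks, and attach to each block an interval $I'\subset(2,7)$ of length one.

Suppose a block starts at $s$. If $u_s$ has no value in $[1,8]$, the block is $\{s\}$ and $I'=(2,3)$.

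Otherwise let $v\in[1,8]$ be a value of $u_s$ for which $|\{u_s=v\}|$ is largest. The next block starts at the first $s'>s$ such that $u_{s'}$ has no value in $(v-1,v+1)$. If there is no such $s'$, the present block is the last one. Let $I'$ be one of $(2,3)$ and $(6,7)$, chosen to be disjoint from $(v-1,v+1)$.

STEP 2: We choose the levels within a block.

For $j$ in the block, $I'$ contains at most $N-1$ values of $u_j$. In the first case of Step 1 it contains none. In the second, $u_j$ has a value in $(v-1,v+1)\subset I\setminus I'$. The inductive hypothesis gives levels $\theta_j\in I'$ which satisfy (a). The terms in (b) for which $j$ and $j+1$ lie in the same block add up, over all blocks, to at most $K_{N-1}(\sup F-\inf F)$.

STEP 3: We estimate the change between blocks.

Let consecutive blocks start at $s$ and $s'$, and put $\Delta=F_{s'}-F_s$. We claim that
$$|\{1\leq u_s\leq8\}|\leq N\Delta.$$
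In the first case of Step 1 this set is empty. In the second, $|u_{s'}-u_s|\geq1$ on $\{u_s=v\}$. So $|\{u_s=v\}|\leq\Delta$, and the claim follows from the choice of $v$.

Now take a point at which $u_s\notin[1,8]$, $|u_{s'-1}-u_s|<1$ and $|u_{s'}-u_s|<1$. At this point $u_{s'-1}$ and $u_{s'}$ are both less than $2$ or both greater than $7$. All our levels lie in $(2,7)$, so the point is not in $Y_{s'-1}\sd Y_{s'}$. By the claim and Chebyshev's inequality,
$$|Y_{s'-1}\sd Y_{s'}|\leq(N+2)\Delta.$$
The numbers $\Delta$ add up to at most $\sup F-\inf F$. Since $h=9$, we may take $K_N=81(K_{N-1}+N+2)$. $\Box$

\section{Hourglasses and Contraction of the Hodge Norm}

Given $c\in V$, let $u_j$ be the step function which Proposition~\ref{Step} attaches to $m_j$ on $(X_j,q_j)$. Write $E(\infty)=\sup E$.

\begin{proposition}\label{Cut}
Let $T\in\{1,2,\dots,\infty\}$ with $E(T)<\infty$, and let $I$ be an open interval of length $h$. There are $\theta_j\in I$ such that the sets $Y_j=\{u_j>\theta_j\}$ form a Delaunay hourglass of duration $T$ with
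$$\cost(\mathbf Y)\leq Ch^{-2}(E(T)-E(0)).$$
\end{proposition}

Proof: By Proposition~\ref{Step}(a) and (\ref{Increments}), for $j<k$ we have
$$\|u_k-u_j\|^2\leq C\left(\|a_k-a_j\|^2+\|b_j\|^2+\|b_k\|^2\right)\leq C'(E(k)-E(j)).$$
Each $u_j$ has at most $N=12g-12+4n$ values. Lemma~\ref{Separation}, with $F_j=C'E(j)$, provides the levels and bounds the second sum in the cost.

By Lemma~\ref{Separation}(a), $u_j$ jumps by at least $9^{-N}h$ across each edge of $\partial Y_j$. By Proposition~\ref{Step}(b), such an edge has $q_j$-length at most $C\|b_j\|/h$. The number of edges is bounded, so $\ell_j(Y_j)\leq C\|b_j\|/h$. Now (\ref{Summable}) bounds the first sum. $\Box$

Proof of Theorem~\ref{Gap}: Normalize $c\in V_0$ so that $E(0)=1$, and put $\eta=E(T)-1$. We first show that $H(X,q;T)^2\leq C\eta$. Since $H\leq1$, we may assume that $\eta$ is less than a small constant.

By (\ref{Summable}) we have $\|b_0\|^2\leq C\eta$. Hence $\|a_0\|^2\geq1-C\eta$ and $\|a_0-u_0\|^2\leq C\eta$. As $a_0$ has mean zero, it follows that $\|u_0-v\|\geq1/2$ for every constant $v$.

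Take $v$ to be a median of $u_0$. There is a value $v'\neq v$ of $u_0$ such that $\mu=|\{u_0=v'\}|$ satisfies
$$\mu\,|v'-v|^2\geq\frac1{4N}.$$
Apply Proposition~\ref{Cut} to the interval between $v$ and $v'$. One of $Y_0$ and its complement contains $\{u_0=v'\}$, and the other has area at least $1/2\geq\mu$. Thus
$$H(X,q;T)^2\leq\frac{C\eta}{\mu\,|v'-v|^2}\leq C'\eta.$$
Consequently, for every nonzero $c\in V_0$,
$$\log\frac{\|c\|_T}{\|c\|_0}=-T+\frac12\log(1+\eta)\geq-T+\frac{H(X,q;T)^2}{C}.$$
The upper bound follows by duality, since $\|c\|_t=\max|c\cdot c'|/\|c'\|_t$ over nonzero $c'\in V_0$. $\Box$

\section{Invariant Sets and Ergodicity}

The following lemma is the argument of \cite{MS}.

\begin{lemma}\label{Limit}
Suppose that pieces $Z_r$ converge in measure to $A$, and that $\ell_{t_r}(Z_r)$ is bounded for some sequence $t_r\to\infty$. Then $A$ is invariant.
\end{lemma}

Proof: Let $\varphi$ be smooth and compactly supported in a flat chart. By Stokes' theorem,
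$$\Big|\int_{Z_r}\partial_y\varphi\Big|\leq\sup|\varphi|\int_{\partial Z_r}|dx|\leq\sup|\varphi|\,e^{-t_r}\ell_{t_r}(Z_r)\longrightarrow0.$$
So $\partial_y\mathbf 1_A=0$. $\Box$

Proof of Theorem~\ref{Main}: We begin with (b). The limit of an hourglass of finite cost is invariant by Lemma~\ref{Limit}.

Conversely, let $A$ be invariant and put $c=[\mathbf 1_A\,dx]$. By Lemma~\ref{Invariant}, $E(\infty)\leq|A|$ and $a_j\to\mathbf 1_A$ in $L^2$. By (\ref{Summable}) and Proposition~\ref{Step}(a), also $u_j\to\mathbf 1_A$. Proposition~\ref{Cut}, with $I=(1/4,3/4)$, gives a Delaunay hourglass of cost at most $C|A|$. Its limit is $A$, because $|Y_j\sd A|\leq16\|u_j-\mathbf 1_A\|^2$. This proves (b), and (a) follows at once.

For (c), any $k$ hourglasses as in the statement give $k$ disjoint invariant sets of positive area. Conversely, let $A_1,\dots,A_k$ be the ergodic components, and put $f=\sum_i i\,\mathbf 1_{A_i}$ and $c=[f\,dx]$. As before, $u_j\to f$. Apply Proposition~\ref{Cut} to each interval $(i+1/4,i+3/4)$ with $1\leq i<k$. The functions $u_j$ are the same for all of these intervals, so we get nested unions of Delaunay triangles
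$$X=Z_j^0\supset Z_j^1\supset\dots\supset Z_j^{k-1}\supset Z_j^k=\emptyset.$$
The differences $Z_j^{i-1}\setminus Z_j^i$ form $k$ disjoint hourglasses of finite cost, with limits $A_i$. $\Box$

Proof of Corollary~\ref{UE}: A transverse measure $\nu$ on a minimal foliation has full support and no atoms. Replacing $|dx|$ by $\nu$, keeping $|dy|$ and rescaling gives a flat surface whose ray is directed by $\nu$. On any ray directed by $\nu$, the ergodic components of area correspond to the ergodic measures which occur in $\nu$ with positive weight. Their number is greatest when $\nu$ is the sum of all the ergodic measures. Now apply Theorem~\ref{Main}. $\Box$

The criterion can also be stated as a zero-one law for the hourglass ratios of segments.

\begin{corollary}\label{ZeroOne}
Suppose there is no vertical cylinder, and let $H_j=\lim_{T\to\infty}H(X_j,q_j;T)$. If $(X,q)$ is ergodic, then $H_j=1$ for all $j$. Otherwise $H_j\to0$.
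\end{corollary}

Proof: The ratio is nondecreasing in $T$, so $H_j$ exists. Suppose $H_j<1$. There are finitely many unions of Delaunay triangles at each time, so a diagonal argument gives an infinite hourglass starting at time $j$ whose cost is less than $\min(|Y_j|,1-|Y_j|)$. Its limit is invariant and has area strictly between $0$ and $1$.

If $(X,q)$ is not ergodic, take a Delaunay hourglass of finite cost whose limit has area strictly between $0$ and $1$. Its tails show that $H_j\to0$. $\Box$

An ergodic ray can therefore be divided into infinitely many segments of hourglass ratio at least $1/2$, and Theorem~\ref{Gap} gains a definite amount on each. On a nonergodic ray with no vertical cylinder, the total gain is bounded for some class in $V_0$, by Lemma~\ref{Invariant}. In this sense Theorem~\ref{Gap} is sharp.

\section{Asymptotic Rays in Higher Genus}

\subsection{Stars of Slit Tori}

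We apply Theorem~\ref{Main} to a family of torus covers, built from slits in the manner of \cite{Veech} and \cite{CM}. Let $d=g-1\geq2$. The data are integers $M_r$ and $k_r^i$, for $r\geq1$ and $i\in\zz/d$, such that
$$d\mid M_r,\qquad 1\leq k_r^i\leq\frac{M_r}{100d}.$$

Let $v_0=(1,0)$ and $v_1=(-\xi_1,1)$, where $\xi_1$ has continued fraction $[0;M_1,M_2,\dots]$. Let $\Lambda$ be the lattice they span, and put $v_{r+1}=M_rv_r+v_{r-1}$. Then $v_r=((-1)^r\xi_r,\eta_r)$, where $\xi_r>0$ decreases, $\eta_r$ increases, and $\xi_{r-1}\eta_r+\xi_r\eta_{r-1}=1$.

Put $t_r=\log\eta_r$. At time $t_r$ the basis $(v_{r-1},v_r)$ of $\Lambda$ consists of vectors of length at most $\sqrt2$, and
$$\log M_r\leq t_{r+1}-t_r\leq\log(M_r+1).$$
Since $d\mid M_r$, the point $p_i=\frac id(v_{r-1}+v_r)$ of $\rr^2/\Lambda$ does not depend on $r$.

For each $i$, the equations
\begin{equation}\label{Recursion}
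x_0^i=0,\qquad x_r^i=\frac{2k_r^i+x_{r-1}^i-x_{r+1}^i}{M_r}\quad(r\geq1)
\end{equation}
have a unique solution with values in $[0,1/2]$, by the contraction principle. It satisfies $k_r^i/M_r\leq x_r^i\leq3k_r^i/M_r$. Put
$$z_r^i=x_r^iv_{r-1}+x_{r-1}^iv_r.$$
Then (\ref{Recursion}) says that $z_{r+1}^i=z_r^i+2k_r^iv_r$.

Take $g$ copies of $\rr^2/\Lambda$, labeled by $*$ and by the elements of $\zz/d$. For each $i$, slit the copies $*$ and $i$ along $[p_i,p_i+z_r^i]$ and glue them crosswise. The result has genus $g$ and $2d$ simple zeros. We call its $g$ tori the \emph{sheets of generation $r$}.

This surface does not depend on $r$. Indeed, the $i$th slits of generations $r$ and $r+1$ both lie in the annulus
$$p_i+[0,x_r^i]\,v_{r-1}+\rr v_r,$$
and these annuli are disjoint for distinct $i$. Let $W_r^i$ be the set of points of the torus covered an odd number of times by the planar triangle with vertices $p_i$, $p_i+z_r^i$, $p_i+z_{r+1}^i$. The third side of this triangle winds $2k_r^i$ times around the annulus. So the boundary of $W_r^i$ modulo 2 consists of the two slits, and $W_r^i$ fills half of the annulus:
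$$|W_r^i|=x_r^i/2.$$
Exchanging the sheets $*$ and $i$ over $W_r^i$, for every $i$, turns generation $r$ into generation $r+1$.

Call the surface $X$. Its area is $g$, and we suppress the rescaling to area one. Its vertical flow covers an irrational linear flow, so there is no vertical cylinder. Every invariant measure projects to a multiple of Lebesgue measure on the torus, and so is absolutely continuous. Hence the ergodic measures are the restrictions of area to its ergodic components.

\begin{proposition}\label{Star}
Let $Q$ be the set of $i$ for which $\sum_rk_r^i/M_r<\infty$. The vertical flow on $X$ has exactly $1+\#Q$ ergodic measures.
\end{proposition}

Proof: For $i\in Q$, the sheets labeled $i$ converge in measure as $r\to\infty$. Their limits $A_i$ are disjoint sets of area one, and they are invariant by Lemma~\ref{Limit}.

Let $A$ be any invariant set, and let $\mathbf Y$ be an hourglass of finite cost with limit $A$. Put $Z_r=Y_{\lfloor t_r\rfloor}$. Then
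$$\ell_{t_r}(Z_r)\to0,\qquad\sum_r|Z_r\sd Z_{r+1}|<\infty.$$
At time $t_r$, every saddle connection shorter than a certain constant is a side of a slit of generation $r$. So for large $r$ the piece $Z_r$ is a union of sheets of generation $r$. Each sheet shares more than half its area with the sheet of the same label in the next generation. Thus the set $S$ of labels occurring in $Z_r$ is eventually constant.

Replacing $A$ by its complement if necessary, assume $*\notin S$. For $i\in S$, the part of sheet $i$ over $W_r^i$ lies in $Z_r\setminus Z_{r+1}$. Hence $\sum_rx_r^i<\infty$, and $i\in Q$. So $A=\bigcup_{i\in S}A_i$. The ergodic components are therefore the $A_i$ and the complement of their union. $\Box$

\subsection{Two Asymptotic Rays}

Proof of Theorem~\ref{Twins}: Use $M_r=100dr^2$ for both surfaces. For $X$, put $k_r^i=r^2$ if $r=4^j$ with $j\equiv i\pmod d$, and put $k_r^i=1$ otherwise. For $X'$, put $k_r'^{\,i}=r^2$ if $r$ is a power of $4$ and $i=0$, and put $k_r'^{\,i}=1$ otherwise. Thus the slits of $X$ take turns being long, while on $X'$ the long slit is always the same one. By Proposition~\ref{Star}, $X$ has one ergodic measure and $X'$ has $g-1$.

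STEP 1: Both foliations are minimal.

At time $t_r$, distinct lifts to the plane of the branch points of either surface are at least $1/(CM_r)$ apart. So for $t_r\leq t\leq t_{r+1}$ they are at least $r^{-4}/C$ apart. A vertical saddle connection would have length $O(e^{-t_r})=O(200^{-r})$ at time $t_r$. Hence there is none, and the foliations are minimal.

STEP 2: Up to relabeling, the slits of the two surfaces nearly agree.

Given a large $r$, choose $j$ with $4^j/2\leq r\leq2\cdot4^j$. For $4^{j-1}<s<4^{j+1}$ we have $k_s^{i+j}=k_s'^{\,i}$ and $M_s\geq2r^2$. By (\ref{Recursion}), the differences $e_s=x_s^{i+j}-x_s'^{\,i}$ satisfy
$$|e_s|\leq r^{-2}\max(|e_{s-1}|,|e_{s+1}|)$$
in this range. Both $r-1$ and $r$ are at distance at least $r/2-1$ from $4^{j-1}$ and $4^{j+1}$. Iterating the inequality gives $|e_{r-1}|,|e_r|\leq r^{2-r}$. So at any time $t\in[t_r,t_{r+1}]$, the vector $z_r^{i+j}-z_r'^{\,i}$ has length at most $Cr^{4-r}$.

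STEP 3: We construct the homeomorphism.

Fix $t\in[t_r,t_{r+1}]$. Translate the torus by $p_j$, which carries $p_i$ to $p_{i+j}$. Then move the other endpoint of each translated slit of $X'$ straight to the corresponding endpoint for $X$. By Steps 1 and 2, this can be done by an isotopy supported in disjoint disks of radius $r^{-4}/C$, whose derivative stays within $Cr^{8-r}$ of the identity.

As their endpoints move, the straight slits remain embedded and disjoint. So they define a continuous family of branched covers, and the isotopy lifts. We obtain a homeomorphism $X'_t\to X_t$ which is $(1+Cr^{8-r})$-bi-Lipschitz. Finally $t\leq t_{r+1}\leq2r\log r+O(r)$, so $r^{8-r}=O(e^{-t/3})$. $\Box$

\section{Further Questions}

Suppose the area measure is ergodic, but the foliation carries a second, singular, ergodic measure. Corollary~\ref{UE} detects this on another ray. Can it be detected on the original ray, from lengths and exchanged areas known up to bounded factors? We suspect that in high genus it cannot.

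Theorem~\ref{GenusTwo} uses only that $V_0$ is a plane. It would be interesting to know on which strata and orbit closures the integral of the spectral gap is an exact test.

The constant in Lemma~\ref{Separation} grows exponentially with the number of values, so our constants grow exponentially with the genus. We do not know the true dependence on the genus in Theorem~\ref{Gap}.

\end{document}
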